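\documentclass[11pt,centertags]{amsart}

\usepackage{times}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\fH}{\mathfrak{H}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introhypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[The Subspace Perturbation Problem]
{An Elementary Solution of a Subspace Perturbation Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let the spectrum of a bounded self-adjoint operator $A$ be the union of two
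sets at distance $d>0$. Kostrykin, Makarov, and Motovilov proved that a
self-adjoint perturbation $V$ changes the associated spectral projections by
less than one in norm if $\|V\|<\frac{2}{2+\pi}d$, or if $\|V\|<d/2$ and the
convex hull of one of the sets misses the other. We give a short proof that
covers both cases at once and uses only the spectral theorem and a finite
telescoping sum. It works for every $\|V\|<d/2$ and every disposition of the
two sets, and so it also answers the question left open by these authors. As
a consequence we obtain the sharp bound $\sqrt2/2$ for the norm of the
difference of the projections.
\end{abstract}

\maketitle

\section{Introduction}

When a bounded self-adjoint operator $V$ is added to a self-adjoint operator
$A$, the spectrum of the sum stays in the closed $\|V\|$-neighborhood of
$\spec(A)$, as the Neumann series for the resolvent shows. Two parts of
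$\spec(A)$ at distance $d$ from each other therefore give rise to separated
parts of $\spec(A+V)$ as long as
\begin{equation}\label{gap}
\|V\|<\frac d2.
\end{equation}
This note compares the spectral subspaces that belong to these parts before
and after the perturbation. We work in the setting of \cite{KMM}.

\begin{introhypothesis}\label{hyp}
The operators $A$ and $V$ on a Hilbert space $\fH$ are bounded and
self-adjoint, and
\begin{equation*}
\spec(A)=\sigma\cup\Sigma,\qquad d=\dist(\sigma,\Sigma)>0,
\end{equation*}
with nonempty sets $\sigma$ and $\Sigma$. We write $\EE_T$ for the spectral
measure of a self-adjoint operator $T$ and put
\begin{equation*}
P=\EE_A(\sigma),\qquad Q=\EE_{A+V}\bigl(U_{d/2}(\sigma)\bigr),
\end{equation*}
where $U_{d/2}(\sigma)=\{\lambda\in\bbR\mid\dist(\lambda,\sigma)<d/2\}$.
\end{introhypothesis}

The main theorem of Kostrykin, Makarov, and Motovilov \cite[Theorem~1]{KMM}
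asserts that $\|P-Q\|<1$ in each of the following two cases:
\begin{enumerate}
\item[(i)] $\|V\|<\frac{2}{2+\pi}d$;
\item[(ii)] $\|V\|<\frac12 d$, and the convex hull of one of the sets
$\sigma$, $\Sigma$ is disjoint from the other set.
\end{enumerate}
They ask whether \emph{condition \eqref{gap} is sufficient by itself}. Since
$\frac{2}{2+\pi}<\frac12$, the following statement contains both cases of
their theorem and answers their question.

\begin{introtheorem}\label{main}
Under Hypothesis \ref{hyp}, if $\|V\|<d/2$, then
\begin{equation*}
\|P-Q\|<1.
\end{equation*}
\end{introtheorem}

In \cite{KMM}, case (i) is deduced from the inequality
\begin{equation}\label{fourier}
\dist(\delta,\Delta)\,\|\EE_A(\delta)\EE_B(\Delta)\|\le\frac\pi2\,\|A-B\|
\end{equation}
for self-adjoint $A$, $B$ and Borel sets $\delta$, $\Delta$ (see \cite{BDK},
\cite{BDM}, \cite{McEachin}). Behind \eqref{fourier} are a Fourier integral
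formula for the solution of the Sylvester equation and the solution of an
extremal problem in $L^1(\bbR)$ \cite{Nagy}. Case (ii) is deduced from a
second result, the Davis--Kahan $\sin\Theta$ theorem \cite{DK}. The constant
$\frac{2}{2+\pi}=0.3889\ldots$ was later raised to $0.4323\ldots$ by Makarov
and Seelmann \cite{MS}, to $0.4541\ldots$ by Albeverio and Motovilov
\cite{AM}, and to $0.4548\ldots$ by Seelmann \cite{Seelmann:estimate}, the
best earlier value known to us. These works also rely on \eqref{fourier} or on
its version for the Sylvester equation, applied along the path $A+sV$.

Our proof, given in full in Section \ref{sec:main}, needs neither
\eqref{fourier} nor the $\sin\Theta$ theorem. We add up spectral components of
a vector from left to right, taking some with respect to $A$ and the others
with respect to $A+V$, and observe that a suitable quadratic form increases
along the partial sums. Inductions of this kind are classical in the minimax
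theory of overdamped systems and self-adjoint operator functions, where they
show that eigenvectors are linearly independent (see Duffin \cite{Duffin},
Rogers \cite{Rogers}, and, for later developments, \cite{LV}, \cite{LS}). We
have not seen them applied to the present problem.

The same argument, combined with a reflection used by Davis and Kahan, gives
more.

\begin{introtheorem}\label{sharp}
Under Hypothesis \ref{hyp}, if $\|V\|<d/2$, then
\begin{equation*}
\|P-Q\|<\frac{\sqrt2}{2}.
\end{equation*}
\end{introtheorem}

This bound was known in case (ii), and for arbitrary $\sigma$ and $\Sigma$
when $\|V\|<d/\pi$ (see \cite[Lemma~2.3]{KMM} and \cite[Corollary~2 and
Remark~2.9]{Seelmann:notes}). We prove it in Section \ref{sec:sharp}, where we
also recall why neither $d/2$ nor $\sqrt2/2$ can be improved. Section
\ref{sec:unbounded} treats unbounded $A$. The proof of Theorem \ref{main} does
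not depend on these two sections.

\section{Proof of Theorem \ref{main}}\label{sec:main}

We begin with a direct consequence of the spectral theorem. For an orthogonal
projection $E$ we write $E^\perp=I-E$.

\begin{lemma}\label{step}
Let $T$ be a bounded self-adjoint operator and let $a\le b$. If
$u-w\in\Ran\EE_T([a,b])$, then
\begin{equation*}
\langle(b-T)u,u\rangle\ge\langle(a-T)w,w\rangle.
\end{equation*}
\end{lemma}

\begin{proof}
The projection $E=\EE_T([a,b])$ commutes with $T$, and $E^\perp u=E^\perp w$.
Hence the left-hand side minus the right-hand side equals
\begin{equation*}
\langle(b-T)Eu,Eu\rangle+\langle(T-a)Ew,Ew\rangle+(b-a)\|E^\perp u\|^2,
\end{equation*}
and all three terms are nonnegative.
\end{proof}

The next statement takes the place of \eqref{fourier} and of the $\sin\Theta$
theorem.

\begin{proposition}\label{key}
Let $A$ and $B$ be bounded self-adjoint operators on $\fH$. If
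$\delta,\Delta\subset\bbR$ are nonempty compact sets with
$\dist(\delta,\Delta)>\|A-B\|$, then
\begin{equation*}
\|\EE_B(\Delta)\EE_A(\delta)\|<1.
\end{equation*}
\end{proposition}

\begin{proof}
Put $r=\dist(\delta,\Delta)$, $\eta=r-\|A-B\|>0$, and $F=\EE_B(\Delta)$. From
the convex hull of $\delta\cup\Delta$ remove the finitely many gaps of
$\delta\cup\Delta$ that have length at least $r$. What remains is a union of
intervals $J_k=[a_k,b_k]$, $k=1,\dots,n$, possibly single points, with
\begin{equation*}
a_{k+1}-b_k\ge r.
\end{equation*}
Each $J_k$ meets exactly one of the sets $\delta$ and $\Delta$. Indeed, if it
met both, a closest pair of points of $\delta\cap J_k$ and $\Delta\cap J_k$
would bound a gap of length at least $r$ inside $J_k$.

Let $x\in\Ran\EE_A(\delta)$. Define
\begin{equation*}
\begin{aligned}
T_k&=A, &\quad x_k&=\EE_A(J_k)x &\quad&\text{if $J_k$ meets $\delta$},\\
T_k&=B, &\quad x_k&=-\EE_B(J_k)Fx &\quad&\text{if $J_k$ meets $\Delta$},
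\end{aligned}
\end{equation*}
and set
\begin{equation*}
z_0=0,\qquad z_k=x_1+\dots+x_k,\qquad q_k=\langle(b_k-T_k)z_k,z_k\rangle.
\end{equation*}
The vectors $x_k$ of the first kind are mutually orthogonal and add up to $x$.
Those of the second kind add up to $-Fx$. In particular, $z_n=F^\perp x$.

Lemma \ref{step} gives $q_1\ge0$ and, for $1\le k<n$,
\begin{equation}\label{monotone}
q_{k+1}\ge\langle(a_{k+1}-T_{k+1})z_k,z_k\rangle\ge q_k+\eta\|z_k\|^2,
\end{equation}
where the second inequality holds because $a_{k+1}-b_k\ge r$ and
$\|T_{k+1}-T_k\|\le\|A-B\|$. Summing \eqref{monotone} over $k$, we get
\begin{equation*}
\eta\sum_{k=1}^n\|z_k\|^2\le q_n+\eta\|z_n\|^2\le C\|F^\perp x\|^2,
\end{equation*}
where $C=\|b_n-T_n\|+\eta$ does not depend on $x$. Therefore
\begin{equation*}
\|x\|^2\le\sum_{k=1}^n\|x_k\|^2=\sum_{k=1}^n\|z_k-z_{k-1}\|^2
\le4\sum_{k=1}^n\|z_k\|^2\le\frac{4C}{\eta}\|F^\perp x\|^2.
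\end{equation*}
Thus $\|Fx\|^2\le\bigl(1-\frac{\eta}{4C}\bigr)\|x\|^2$ for all
$x\in\Ran\EE_A(\delta)$, which proves the claim.
\end{proof}

The passage from products of projections to their difference is the same as
in \cite{KMM}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega$ and $\Omega$ be the closed $\|V\|$-neighborhoods of the compact
sets $\sigma$ and $\Sigma$, respectively. They cover $\spec(A+V)$, so
\eqref{gap} gives $Q=\EE_{A+V}(\omega)$ and $Q^\perp=\EE_{A+V}(\Omega)$. Both
$\dist(\sigma,\Omega)$ and $\dist(\Sigma,\omega)$ are at least
$d-\|V\|>\|V\|$. By Proposition \ref{key} with $B=A+V$,
\begin{equation*}
\|Q^\perp P\|<1\qquad\text{and}\qquad\|QP^\perp\|<1.
\end{equation*}
Finally, $P-Q=Q^\perp P-QP^\perp$, so that for every $x\in\fH$
\begin{equation}\label{max}
\begin{split}
\|(P-Q)x\|^2&=\|Q^\perp Px\|^2+\|QP^\perp x\|^2\\
&\le\max\bigl\{\|Q^\perp P\|^2,\|QP^\perp\|^2\bigr\}
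\bigl(\|Px\|^2+\|P^\perp x\|^2\bigr).
\end{split}
\end{equation}
Hence $\|P-Q\|<1$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

We first exclude the single value $\sqrt2/2$ and then argue by continuity.
The comparison of $A$ with its reflection in $\Ran Q$ is due to Davis and
Kahan \cite[Section~7]{DK}, and we combine it with continuity as Seelmann does
in \cite[Section~2]{Seelmann:notes}. The only new ingredient is Proposition
\ref{key}.

\begin{lemma}\label{excluded}
Under Hypothesis \ref{hyp} and condition \eqref{gap}, one has
$\|P-Q\|\ne\sqrt2/2$.
\end{lemma}

\begin{proof}
The operator $K=2Q-I$ is self-adjoint and unitary, and it commutes with $A+V$.
Hence $B=KAK$ satisfies
\begin{equation*}
\|A-B\|=\|KVK-V\|\le2\|V\|<d.
\end{equation*}
Moreover, $\EE_B(\sigma)=KPK$ and $\EE_B(\Sigma)=(KPK)^\perp$. Apply
Proposition \ref{key} to the pairs $(\sigma,\Sigma)$ and $(\Sigma,\sigma)$,
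and then \eqref{max} with $KPK$ in place of $Q$. This gives $\|P-KPK\|<1$.
Since $(P-KPK)K=2(PQ-QP)$, we obtain $\|PQ-QP\|<1/2$.

The self-adjoint operators $M=P-Q$ and $N=P+Q-I$ satisfy $M^2+N^2=I$ and
$MN=PQ-QP$. Consequently,
\begin{equation*}
\|M^2-M^4\|=\|(MN)(MN)^*\|=\|PQ-QP\|^2<\frac14,
\end{equation*}
and so $1/2\notin\spec(M^2)$. As $\|M\|^2\in\spec(M^2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
With $\omega$ and $\Omega$ as in the proof of Theorem \ref{main}, choose a
continuous function $g\colon\bbR\to[0,1]$ such that
\begin{equation}\label{g}
g=1\ \text{ on }\omega,\qquad g=0\ \text{ on }\Omega.
\end{equation}
For $s\in[0,1]$ the spectrum of $A+sV$ lies in $\omega\cup\Omega$, and hence
\begin{equation*}
Q(s):=\EE_{A+sV}\bigl(U_{d/2}(\sigma)\bigr)=g(A+sV).
\end{equation*}
Uniform approximation of $g$ by polynomials on $\omega\cup\Omega$ shows that
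$Q(s)$ is norm continuous in $s$. The continuous function $\|P-Q(s)\|$
vanishes at $s=0$ and, by Lemma \ref{excluded} applied to $sV$, never takes
the value $\sqrt2/2$. It is therefore less than $\sqrt2/2$ at $s=1$.
\end{proof}

A standard example (cf.\ \cite[Remark~2.9]{Seelmann:notes}) shows that the
constants in both theorems are optimal.

\begin{example}
In $\fH=\bbC^2$ take, for $0\le\vartheta\le\pi/4$,
\begin{equation*}
A=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
V=\frac{\sin2\vartheta}{2}
\begin{pmatrix}-\sin2\vartheta&\cos2\vartheta\\
\cos2\vartheta&\sin2\vartheta\end{pmatrix},
\end{equation*}
with $\sigma=\{1/2\}$ and $\Sigma=\{-1/2\}$. Then $d=1$,
$\|V\|=\frac12\sin2\vartheta$, and
\begin{equation*}
A+V=\frac{\cos2\vartheta}{2}
\begin{pmatrix}\cos2\vartheta&\sin2\vartheta\\
\sin2\vartheta&-\cos2\vartheta\end{pmatrix}.
\end{equation*}
For $\vartheta<\pi/4$ condition \eqref{gap} holds and $\Ran Q$ is spanned by
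$(\cos\vartheta,\sin\vartheta)$. Thus $\|P-Q\|=\sin\vartheta$, which tends to
$\sqrt2/2$ as $\vartheta\to\pi/4$. For $\vartheta=\pi/4$ we have $\|V\|=d/2$
and $A+V=0$, so that $Q=0$ and $\|P-Q\|=1$.
\end{example}

\section{Unbounded operators}\label{sec:unbounded}

In \cite{AM} and \cite{Seelmann:estimate} the question of \cite{KMM} is posed
for possibly unbounded $A$. The bound in Theorem \ref{sharp} does not depend
on $A$, so a truncation settles this version as well.

\begin{corollary}
Assume Hypothesis \ref{hyp}, except that the self-adjoint operator $A$ may be
unbounded. If $\|V\|<d/2$, then $\|P-Q\|\le\sqrt2/2$.
\end{corollary}

\begin{proof}
We use the following standard fact \cite[Theorems VIII.20(b) and
VIII.25(a)]{RS}. If $T$ is self-adjoint, $T_m$ are bounded and self-adjoint,
and $T_mx\to Tx$ for all $x\in\Dom(T)$, then $g(T_m)\to g(T)$ strongly for
every bounded continuous function $g$ on $\bbR$.

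Fix $\lambda_0\in\sigma$, and put $E_m=\EE_A([-m,m])$ and
$A_m=AE_m+\lambda_0E_m^\perp$. Then $A_m$ is bounded and self-adjoint, and
$A_mx\to Ax$ for $x\in\Dom(A)$. The spectrum of $A_m$ is contained in
$\sigma\cup\Sigma$ and, for large $m$, meets both sets. With $g$ as in
\eqref{g}, the projections that Hypothesis \ref{hyp} assigns to $A_m$, $V$,
and the part $\sigma\cap\spec(A_m)$ are $g(A_m)$ and $g(A_m+V)$. Hence
\begin{equation*}
\|g(A_m)-g(A_m+V)\|<\frac{\sqrt2}{2}
\end{equation*}
by Theorem \ref{sharp}. The operators under the norm converge strongly to
$g(A)-g(A+V)=P-Q$, and the claim follows.
\end{proof}

\end{document}
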